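\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Zp}{\mathbf Z_p}
\newcommand{\Fl}{\overline{\mathbf F}_\ell}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sht}{\operatorname{Sht}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Par}{\operatorname{Par}}
\newcommand{\BC}{\operatorname{BC}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pD}{{}^pD}
\newcommand{\DD}{\mathbf D}
\newcommand{\BB}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
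\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\fL}{\mathfrak L}

\begin{document}

\title[Exactness of Whittaker coefficients]{Exactness of Whittaker Coefficients on $\mathrm{Bun}_G$ and the Cohomology of Local Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a representation with a Whittaker model occurs in the mod $\ell$ cohomology of a basic local Shimura variety only in the middle degree, for every quasi-split $p$-adic group and every $\ell\ne p$. This follows from the perverse exactness of Whittaker coefficients on $\Bun_G$, predicted by Hansen. We prove exactness for torsion sheaves, up to a fixed power of $\ell$ that is trivial for parity kernels, and hence for $\ell$-adic sheaves admitting a lattice. The main new input is an Artin vanishing theorem for sheaves that are constructible along Newton strata but need not be Zariski-constructible.
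\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hansen and Scholze conjectured that local Shimura varieties are Stein \cite[Conjecture~1.10]{HanSC}. Yang \cite{Yan26} has proved this for the basic $\GL_n$ tower with $\mu=(1,1,0^{n-2})$ and $n$ odd. The purpose of the conjecture is to locate representations in cohomology: a smooth Stein space of dimension $d$ has no compactly supported cohomology below degree $d$. Steinness does not say which representations occur above that degree. For Drinfeld's space, each degree from $d$ to $2d$ carries a generalized Steinberg representation \cite{SS91}, and only the one in degree $d$ has a Whittaker model.

Boyer \cite{Boy09} computed the $\ell$-adic cohomology of the Lubin--Tate tower. For other towers, middle-degree theorems have required the $L$-parameter to be supercuspidal \cite{HanSC}, or generic in the sense originating with Caraiani--Scholze \cite{CS17,Kos21,HL23,YZ25}. Both conditions exclude the parameter of the Steinberg representation. A principle covering all parameters is Hansen's prediction \cite{Han23} that the Langlands functor $c_\psi:D(\Bun_G)\to\operatorname{QCoh}(\Par_G)$ is exact for the perverse $t$-structure on the source and the standard one on the target. Its counterpart on a projective curve is a theorem of F\ae rgeman--Raskin \cite{FR22}; see also \cite{NT22}. An analogue for Deligne--Lusztig varieties is due to Dudas \cite{Dud09}.

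We prove an integral form of this prediction, with no condition on the parameter. Let $E/\Qp$ be finite, and let $G/E$ be a quasi-split connected reductive group with Borel subgroup $TN$. Fix a prime $\ell\ne p$, put $O=W(\Fl)$, and fix a generic character $\psi:N(E)\to O^\times$. Write $\pi_{N,\psi}$ for the $\psi$-coinvariants of $N(E)$ in $\pi$, and put $W_\psi=\operatorname{c-Ind}_{N(E)}^{G(E)}\psi$. A \emph{torsion ring} will mean an $O$-algebra $\Lambda$ killed by a power of $\ell$. For $b\in B(G)$, let $i_b$ be the inclusion of the corresponding stratum of $\Bun_G$, and put $d_b=\langle2\rho,\nu_b\rangle$.

\begin{theorem}\label{thm:shimura}
Let $(G,b,\mu)$ be a local Shimura datum of dimension $d$, and let $M_\infty$ be its geometric infinite-level space. For every torsion ring $\Lambda$,
\[
H^i_c(M_\infty,\Lambda)_{N,\psi}=0\qquad\text{unless}\qquad d\le i\le d+d_b.
\]
In particular, if $b$ is basic, an irreducible $\Fl$-representation of $G(E)$ with a Whittaker model can be a subquotient of $H^i_c(M_\infty,\Fl)$ only for $i=d$.
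\end{theorem}

A complex $A$ on $\Bun_G$ lies in $\pD^{\le0}$ if $i_b^*A\in D^{\le d_b}$ for all $b$, and in $\pD^{\ge0}$ if $i_b^!A\in D^{\ge d_b}$ for all $b$. Let $V$ be a representation of $\widehat G$ on a finite free $O$-module, with Satake sheaf $\cS_V$ and Hecke operator $T_V$ \cite{FS26}. The $V$th \emph{Whittaker coefficient} of $A$ is
\[
\Phi_V(A)=(i_1^*T_VA)_{N,\psi}.
\]
Call $V$ \emph{even} if $\cS_V\otimes\Fl$ is a parity complex. This means that its stalks on each Schubert cell, and those of its Verdier dual, lie in degrees congruent modulo $2$ to the dimension of the cell. Summands of tensor products of minuscule representations are even for every $\ell$ (Lemma~\ref{lem:minuscule}); these include all tilting modules for $\GL_n$. For general $G$, all tilting modules are even once $\ell$ exceeds a bound depending on the root datum \cite[\S6]{Fen23}.

\begin{theorem}\label{thm:exact}
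For every $V$ there is an integer $a\ge0$ with the following property. Let $\Lambda$ be a torsion ring and $A\in D(\Bun_G,\Lambda)$. Suppose that $A\in\pD^{\le0}$ and $i>0$, or that $A\in\pD^{\ge0}$ and $i<0$. Then $\ell^a$ kills
\[
H^i\Phi_V(A)\qquad\text{and}\qquad H^iR\Hom(i_{1!}W_\psi,T_VA).
\]
If $V$ is even, one can take $a=0$, so both functors are $t$-exact.
\end{theorem}

\begin{theorem}\label{thm:rational}
Let $L/O[1/\ell]$ be a finite extension containing $\sqrt p$, and let $A\in D_{\mathrm{lis}}(\Bun_G,\cO_L)$ be universally locally acyclic. If $A\otimes^{\mathbf L}\Fl$ lies in $\pD^{\le0}$, respectively $\pD^{\ge0}$, then $c_\psi(A[1/\ell])$ lies in degrees $\le0$, respectively $\ge0$. Thus $c_\psi$ takes a perverse sheaf with such a lattice to a quasi-coherent sheaf.
\end{theorem}

Theorem~\ref{thm:rational} does not cover sheaves without a lattice, such as those with $\ell$-adically unbounded parameter. For these, Hansen's prediction is not proved here. We neither use nor prove the Stein conjecture.

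\smallskip\noindent\textit{Outline of the proof.} We filter the affine Grassmannian by semi-infinite orbits. A Casselman--Shalika calculation expresses $\Phi_V(A)$ through the compactly supported cohomology of the pullback of $A$ to the big cells of Schubert varieties. For minuscule cocharacters these cells are affine spaces, so one wants to apply Artin vanishing.

Artin vanishing on affinoids has been developed for Zariski-constructible sheaves \cite{Han20,BM21,GZ24}. Newton strata are not Zariski-constructible, and a bound on stalks alone is insufficient, as extension by zero from an open disc shows. We isolate a further property: a class that vanishes on all smaller tubes vanishes on the closed tube. This property follows from local acyclicity and survives both pro-$p$ covers and passage to generic fibres. Together with the bound on stalks, it implies Artin vanishing by descending induction on residual dimension (Theorem~\ref{thm:artin}). As in \cite{CS17}, nearby cycles provide the link with the algebraic theorem.

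Big cells are diamonds in general, but they are covered by open polydiscs. This gives left exactness of $\Phi_V$. Whittaker functionals can be computed on compact open subgroups, so Verdier duality turns left exactness into right exactness.

\smallskip\noindent\textit{Organization.} Section~\ref{sec:artin} proves the vanishing theorem, and Section~\ref{sec:balls} applies it to big cells and shtuka spaces. Section~\ref{sec:cs} computes the local Whittaker integrals. Section~\ref{sec:proofs} proves the main theorems. Appendix~\ref{app:rodier} gives the compact approximation of $W_\psi$ over $O$, for every $p$.

\section{Artin vanishing on affinoids}\label{sec:artin}

Fix a complete algebraically closed field $C$ of characteristic $p$ with $|C^\times|=\mathbf R_{>0}$. All spaces are over $C$, and rigid spaces are identified with their diamonds. We use the six functors of \cite{Sch17,FS26,GHW22}, write $\DD$ for Verdier duality, and ignore Tate twists. ``ULA'' means universally locally acyclic over the base field. In this section the coefficients are $\Fl$.

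\subsection{Towers and residual dimension}\label{subsec:towers}
Let $x$ be a rank-one point of a locally spatial diamond $Y$, and let $\Spa C(x)\to Y$ be a quasi-pro-\'etale geometric point with image $x$. The \emph{residual dimension} $d(x)$ is the transcendence degree of the residue field of $C(x)$ over that of $C$. It is unchanged by quasi-pro-\'etale maps. If $x'$ maps to $x$, then $d(x')-d(x)$ is the residual dimension of $x'$ in the fibre over $C(x)$.

Let $Y'\to Y$ be a torsor under a locally pro-$p$ group $\Gamma$. Let $U\to Y'$ be separated and \'etale, with $U$ spatial. By the limit arguments of \cite[Propositions~11.23 and~14.9]{Sch17}, $U$ descends to an \'etale map $U/\Gamma'\to Y$ for all small open pro-$p$ subgroups $\Gamma'\subset\Gamma$. Any given section of $\cO^+/\varpi$ on $U$, for $\varpi$ a pseudo-uniformizer, descends for small $\Gamma'$. If $A$ is a complex on $Y$, then $H^*(U,A)$ and $H_c^*(U,A)$ are smooth representations of $\Gamma'$, and
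\begin{equation}\label{eq:descent}
H^*(U/\Gamma',A)=H^*(U,A)^{\Gamma'},\qquad H_c^*(U/\Gamma',A)=H_c^*(U,A)^{\Gamma'}.
\end{equation}

Now let $\cY=[Y_0/H]$, where $H$ is a locally pro-$p$ group acting continuously on a partially proper locally spatial diamond $Y_0$ of finite transcendence dimension. A \emph{tower} over $\cY$ is a map $Y\to Y_0\to\cY$ whose first arrow is a finite composite of separated \'etale maps and torsors under locally pro-$p$ groups. Let $U$ be spatial, and separated and \'etale over $Y$. Descending it through each torsor, including $Y_0\to\cY$, gives a qcqs stack $\cU$ \'etale over $\cY$. We call $\cU$ a \emph{model} of $U$. By \eqref{eq:descent}, the cohomology of a model injects into that of $U$, and every class on $U$ comes from some model. The same holds with compact supports.

\subsection{Tubes}
Let $U$ be a spatial diamond, or a model, over a complete algebraically closed extension $C'/C$. Let $f$ be a section of $\cO^+/\varpi$ on $U$. For $|\varpi|\le r<1$ put $U_r=\{|f|\le r\}$. Let $j$ be the inclusion of the open subset $\{|f|=1\}$, and put
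\[
A_f=\operatorname{cone}(j_!j^*A\to A).
\]
Thus $A_f$ is the restriction of $A$ to the closed tube $\{|f|<1\}$. This tube can be larger than $\bigcup_rU_r$, because of points of higher rank. Consider the implication
\begin{equation}\label{eq:T}
\alpha\in H^i(U,A)\text{ vanishes on every }U_r\quad\Longrightarrow\quad\alpha\text{ maps to zero in }H^i(U,A_f).
\end{equation}
A bounded complex $A$ on a locally spatial diamond $Y$ has \emph{property} (T) if \eqref{eq:T} holds for all $C'$, all spatial $U$ separated and \'etale over $Y_{C'}$, and all $f$ and $i$.

\begin{lemma}\label{lem:T}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Property \textup{(T)} is preserved by extension of $C$, by pullback along separated \'etale maps and torsors under locally pro-$p$ groups, and by pushforward along closed immersions.
\item If $Y\to\cY$ is a tower and $A$ is bounded and ULA on $\cY$, then $A|_Y$ is overconvergent and has property \textup{(T)}.
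\end{enumerate}
\end{lemma}

\begin{proof}
In (i), only torsors need an argument. Descend $U$, $f$ and $\alpha$ to $U/\Gamma'$. By \eqref{eq:descent}, the descended class vanishes on every $U_r/\Gamma'$, so \eqref{eq:T} applies to it.

For (ii), overconvergence is part of local acyclicity \cite[\S IV.2.1]{FS26}. By the same descent, it suffices to prove \eqref{eq:T} on a model $\cU$, where $A$ is ULA.

Let $\BB$ be the closed unit disc with coordinate $z$. Let $h:\BB^\circ=\bigcup_r\BB_r\to\BB$ and $j:\{|z|=1\}\to\BB$ be the inclusions. The complement of $\BB^\circ$ is the closure of $\{|z|=1\}$, so there is a triangle $h_!\Fl\to\Fl\to Rj_*\Fl$. The sheaf $j_!\Fl$ is reflexive \cite[Theorem~25.1]{Sch17}. Dualizing the triangle therefore gives $Rh_*\Fl=(\Fl)_z$.

For every complex $F$ on $\BB$, local acyclicity gives
\[
A\boxtimes F=R\mathcal Hom(\mathrm{pr}_1^*\DD A,\mathrm{pr}_2^!F);
\]
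see \cite[Proposition~IV.2.19 and Corollary~IV.2.25]{FS26}, which apply to $\cU$ by smooth descent. The same formula holds over $\BB^\circ$, and its right side commutes with $Rh_*$. Hence
\begin{equation}\label{eq:basechange}
A\boxtimes(\Fl)_z=R(1\times h)_*(A\boxtimes\Fl).
\end{equation}

Take sections of \eqref{eq:basechange} over the open substack $Q=\{|f-z|\le|\varpi|\}$ of $\cU\times\BB$. On $Q$, the tubes of $f$ and $z$ coincide. The projection $Q\to\cU$ is a $v$-locally trivial fibration in closed discs, so pullback along it preserves cohomology. We obtain
\[
R\Gamma(\cU,A_f)=R\Gamma\Bigl(\bigcup_r\cU_r,A\Bigr).
\]
The right side is dual to $\varinjlim_rR\Gamma_c(\cU_r,\DD A)$. Its $i$th cohomology is therefore $\varprojlim_rH^i(\cU_r,A)$, which proves \eqref{eq:T}.
\end{proof}

\subsection{Generic fibres}
Let $X$ be a separated rigid space of finite dimension over $C$. Let $C_k$ be a completed algebraic closure of the residue field at the Gauss point of $\BB^k$. A \emph{$k$-generic fibre} of $X$ is an affinoid over $C_k$ of the form
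\[
P=U\times_W\Spa C_k.
\]
Here $U$ is an affinoid \'etale over $X$, $W$ is an affinoid \'etale neighbourhood of $\Spa C_k\to\BB^k$, and $U\to W$ is any morphism. Such a fibre is empty if $k>\dim X$.

As $W$ shrinks, functions on $U$ become dense in $\cO(P)$. This has two consequences.
\begin{enumerate}[label=(\alph*)]
\item An affinoid \'etale over $P$ is again a $k$-generic fibre, by approximation of an \'etale presentation \cite[\S1.7]{Hub96}.
\item Given $f_1,\ldots,f_e\in\cO^+(P)$, one may perturb them arbitrarily little so that the geometric fibre of $P\to\BB^e_{C_k}$ at the Gauss point is a $(k+e)$-generic fibre.
\end{enumerate}

\begin{lemma}\label{lem:fibre}
If $A$ has property \textup{(T)} on $X$, then \eqref{eq:T} holds on every $k$-generic fibre $P$, for every $f\in\cO^+(P)$.
\end{lemma}

\begin{proof}
Let $y\in W$ be the image of $\Spa C_k$, with completed residue field $F\subset C_k$. The space $W_{C_k}$ has a tautological rational point. Choose a closed polydisc $\Delta\subset W_{C_k}$ around it that maps isomorphically onto a polydisc of radius less than one in $\BB^k_{C_k}$. Every polynomial over $C$ has constant absolute value on $\Delta$, equal to its Gauss norm. Since $\Delta$ is connected, $\Delta\to W$ factors through $\Spa F$.

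We now have two embeddings of $F$ in $\cO(\Delta)$: this one, and the inclusion through the constants $C_k$. They agree at the tautological point. A unit of $\cO^+(\Delta)$ is constant modulo topologically nilpotent elements, so the embeddings have the same reduction. By Hensel's lemma, the first extends to the completed maximal unramified extension $F^{\mathrm{ur}}$.

The value group of $F$ is divisible, so the Galois group of $F^{\mathrm{ur}}$ is pro-$p$. Thus
\[
\Delta'=\Delta\times_{\Spa F^{\mathrm{ur}}}\Spa C_k
\]
is a pro-$p$ torsor over $\Delta$. Regard $\Delta'$ as a space over $C_k$ through the second projection. Then
\[
P\times_{C_k}\Delta'=U\times_W\Delta'
\]
is a pro-$p$ torsor over $U\times_W\Delta$, which is open in $U_{C_k}$. By Lemma~\ref{lem:T}(i), a class $\alpha$ as in \eqref{eq:T} maps to zero in $H^i(P\times_{C_k}\Delta',A_f)$. Restrict to a geometric point of $\Delta'$. Cohomology is invariant under extension of the algebraically closed base field \cite[Theorem~19.5]{Sch17}, so $\alpha$ already maps to zero in $H^i(P,A_f)$.
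\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{thm:artin}
Let $A$ be a bounded overconvergent complex on $X$ with property \textup{(T)}. Suppose that $A_x\in D^{\le-d(x)}$ for every rank-one point $x$. Then $R\Gamma(U,A)\in D^{\le0}$ for every affinoid $U$ \'etale over $X$.
\end{theorem}

\begin{proof}
We show by descending induction on $k$ that $R\Gamma(P,A)\in D^{\le-k}$ for every $k$-generic fibre $P$. The case $k=0$ is the theorem, and the case $k>\dim X$ is empty. Fix $i>-k$, and suppose that $\alpha\in H^i(P,A)$ is nonzero.

\smallskip\noindent\textit{Step 1. For every $f\in\cO^+(P)$, there are $c\in\cO_{C_k}$ and $r<1$ such that $\alpha$ is nonzero on $\{|f-c|\le r\}$.}

Let $\widetilde P$ be the canonical reduction of $P$, an affine scheme of finite type. Let $\Psi$ be the nearby-cycle complex of $A$ on $\widetilde P$. Its stalk at a geometric point over $s$ is $\varinjlim R\Gamma(P',A)$, where $P'$ runs through the generic fibres of the lifts of the affine \'etale neighbourhoods of that point.

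Suppose that the closure of $s$ has dimension $e>0$. Choose $f_1,\ldots,f_e$ as in (b) whose reductions form a transcendence basis at $s$. The neighbourhoods can be refined by pulling back \'etale neighbourhoods of the geometric generic point of $\mathbf A^e$. Therefore
\[
\Psi_s=\varinjlim_{P'}R\Gamma\bigl(P'\times_{\BB^e_{C_k}}\Spa C_{k+e},A\bigr)^{J},
\]
where $J$ is the inertia group at the Gauss point. Since $J$ is pro-$p$, induction gives $\Psi_s\in D^{\le-k-e}$.

Thus $\mathcal H^q\Psi$ is supported on points of dimension at most $\max(0,-k-q)$. By Artin's theorem for affine schemes, $H^m(\widetilde P,\mathcal H^q\Psi)=0$ whenever $m>0$ and $m+q>-k$. It follows that $H^i(P,A)$ injects into $H^0(\widetilde P,\mathcal H^i\Psi)$. Hence $\alpha$ has nonzero germ at some closed point $s$.

Choose $c$ lifting the value of $f$ at $s$. The stalk of nearby cycles at $s$ depends only on the restriction of the complex to the preimage of $s$ under specialization \cite[Theorem~3.5.8 and Corollary~3.5.11]{Hub96}. This preimage lies in $\{|f-c|<1\}$, so $\alpha$ has nonzero image in $H^i(P,A_{f-c})$. Now apply Lemma~\ref{lem:fibre}.

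\smallskip\noindent\textit{Step 2. For every $f\in\cO(P)$, the class $\alpha$ is nonzero on $\{|f|\le1\}$ or on $\{|f|\ge1\}$.}

Suppose not. Call a closed disc in $\mathbf A^1_{C_k}$ \emph{occupied} if $\alpha$ is nonzero on its preimage under $f$. Large discs are occupied. The coordinate has constant absolute value on any disc not containing $0$, so every occupied disc has centre $0$ and radius greater than $1$. Let $r_0\ge1$ be the infimum of these radii. Overconvergence gives
\[
H^i(\{|f|\le r_0\},A)=\varinjlim_{r>r_0}H^i(\{|f|\le r\},A).
\]
Hence the disc of radius $r_0$ is occupied. Its preimage is a $k$-generic fibre, so Step~1 produces a strictly smaller occupied disc. This is a contradiction.

\smallskip\noindent\textit{Step 3. The class $\alpha$ vanishes locally on $P$.}

Take a point of $P$, with rank-one generization $x$ and completed residue field $F$. By overconvergence, the germ of $\alpha$ lies in the Galois cohomology group $H^i(F,A_x)$. Let $e$ be the residual dimension of $x$ over $C_k$. The inertia group of $F$ is pro-$p$, so $\operatorname{cd}_\ell F\le e$. The image of $x$ in $X$ has residual dimension $k+e$, so $A_x\in D^{\le-k-e}$. The germ is therefore zero.

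\smallskip
Every open cover of an affinoid can be refined by iterating finitely many covers of the type in Step~2; this is Tate's reduction to Laurent covers \cite[\S8.2.2]{BGR84}. All the pieces are $k$-generic fibres. Steps~2 and~3 thus contradict $\alpha\ne0$.
\end{proof}

\section{Big cells and shtuka spaces}\label{sec:balls}

Fix an untilt of $C$ over $E$, and let $\infty$ be the corresponding point of the Fargues--Fontaine curve. Write $B^+\subset B$ for the de Rham period sheaves at $\infty$, $t$ for a uniformizer, and $B_e$ for the sheaf of functions with poles only at $\infty$. The group $G$ splits over $B^+(C)$, and roots and cocharacters will be absolute ones.

Let $\Gr=LG/L^+G$. For dominant $\lambda$, let $\Gr_\lambda$ be the Schubert cell, of dimension $d_\lambda=\langle2\rho,\lambda\rangle$. Let $\beta:\Gr\to\Bun_G$ be given by modifying the trivial bundle. This map is invariant under $G(B_e)$. Base change to $C$ does not change $D(\Bun_G,\Lambda)$ \cite[Corollary~V.2.3]{FS26}.

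\subsection{Covers by polydiscs}

\begin{proposition}\label{prop:criterion}
Let $Y\to\cY$ be a tower such that $Y$ is a closed subdiamond of an open polydisc. Let $A$ be a bounded ULA complex of $\Fl$-sheaves on $\cY$, with $(\DD A)_x\in D^{\le-d(x)}$ for all rank-one $x\in Y$. Then $R\Gamma_c(\cU,A)\in D^{\ge0}$ for every model $\cU$ of the intersection of $Y$ with a closed subpolydisc. Consequently $R\Gamma_c(Y,A)\in D^{\ge0}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:T}, the pushforward of $(\DD A)|_Y$ to the polydisc satisfies the hypotheses of Theorem~\ref{thm:artin}. That theorem and \eqref{eq:descent} give $R\Gamma(\cU,\DD A)\in D^{\le0}$. This complex is the linear dual of $R\Gamma_c(\cU,A)$. The last assertion follows by passing to the limit over models and radii.
\end{proof}

\begin{lemma}\label{lem:BC}
Let $\mathcal F$ be a vector bundle of degree $k$ with positive slopes. Then $\BC(\mathcal F)$ is the quotient of a $k$-dimensional open polydisc by a free action of a finite-dimensional $E$-vector space. The same holds for $B^+/t^k$, and in that case the quotient map lifts to $B^+$.
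\end{lemma}

\begin{proof}
For large $r$ there is an exact sequence $0\to\cO^m\to\cO(1/r)^k\to\mathcal F\to0$, and $\BC(\cO(1/r))$ is an open disc \cite[Corollary~II.3.3 and Proposition~II.2.5]{FS26}. This proves the first assertion. For the second, compose with the map $\BC(\cO(k))\to B^+\to B^+/t^k$, which is an $E$-torsor.
\end{proof}

\subsection{Vanishing on the big cell}
For dominant $\lambda$, the \emph{big cell} is the open subspace
\[
\Sigma_\lambda=L^+N\cdot t^\lambda=L^+N/t^\lambda L^+Nt^{-\lambda}\subset\Gr_\lambda.
\]

\begin{lemma}\label{lem:cellcover}
There is a map from an open polydisc to $\Sigma_\lambda$ that is a composite of torsors under finite-dimensional $E$-vector spaces.
\end{lemma}

\begin{proof}
Order the positive roots $\alpha_1,\alpha_2,\ldots$ by increasing height. Let $N_i$ be the normal subgroup generated by the root groups after $\alpha_i$, and put $\Sigma^i=L^+N_i\backslash\Sigma_\lambda$. The root group of $\alpha_i$ is central in $N/N_i$. Hence $\Sigma^i\to\Sigma^{i-1}$ is a torsor under $B^+/t^k$, where $k=\langle\alpha_i,\lambda\rangle$.

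Suppose that $\Delta\to\Sigma^{i-1}$ is a cover of the required kind that lifts to $L^+N$. The lift identifies $\Delta\times_{\Sigma^{i-1}}\Sigma^i$ with $\Delta\times B^+/t^k$. Lemma~\ref{lem:BC} gives a cover of this product, which again lifts to $L^+N$.
\end{proof}

\begin{lemma}\label{lem:dimension}
If a rank-one point $x\in\Gr_\lambda$ maps to the stratum $b$, then $d(x)\le d_\lambda-d_b$.
\end{lemma}

\begin{proof}
A Schubert cell is an iterated fibration with smooth rigid fibres \cite[\S VI.2]{FS26}. Its points therefore have residual dimension at most its dimension.

Consider pairs consisting of $x\in\Gr_\lambda$ and an isomorphism $\beta(x)\simeq\mathcal E_b$. Reversing the modification exhibits this space as a $G(E)$-torsor over an open subset of a Schubert cell of dimension $d_\lambda$. Its fibre over $x$ is $\operatorname{Aut}(\mathcal E_b)$. The identity component of that group is an iterated extension of positive Banach--Colmez spaces of total degree $d_b$ \cite[Proposition~III.5.1]{FS26}. By Lemma~\ref{lem:BC}, the fibre has a point of residual dimension $d_b$ over $C(x)$. Additivity gives $d(x)+d_b\le d_\lambda$.
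\end{proof}

\begin{theorem}\label{thm:cell}
Let $\Lambda=O/\ell^n$ and $A\in\pD^{\ge0}(\Bun_G,\Lambda)$. Then $R\Gamma_c(\Sigma_\lambda,\beta^*A)\in D^{\ge d_\lambda}$.
\end{theorem}

\begin{proof}
Let $\Delta\to\Sigma_\lambda$ be as in Lemma~\ref{lem:cellcover}. It defines a tower over $\cY=[\Gr_\lambda/G(E)]$. The map $\cY\to\Bun_G$ is representable and cohomologically smooth of dimension $d_\lambda$ \cite[proof of Theorem~IV.1.19]{FS26}.

The compactly supported cohomology of $\Sigma_\lambda$ is obtained from that of $\Delta$ by successive coinvariants under $E$-vector spaces. These groups are unions of pro-$p$ groups, so their coinvariants are exact. By \S\ref{subsec:towers}, it now suffices to show that
\[
R\Gamma_c(\cU,g^*A)\in D^{\ge d_\lambda}
\]
for each model $\cU$ of a closed polydisc in $\Delta$, where $g:\cU\to\Bun_G$ is the natural map.

The object $g_!\Lambda$ is compact, since $g$ is smooth and $R\Gamma(\cU,-)$ commutes with sums. Bernstein--Zelevinsky duality \cite[Theorem~V.5.1]{FS26} gives a compact object $M$ such that
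\[
R\Gamma_c(\cU,g^*A)=R\Hom(M,A)\qquad\text{for all }A.
\]
We must prove that $M\in\pD^{\le-d_\lambda}$.

Otherwise, the top cohomology of some $i_b^*M$ lies in a degree $j>d_b-d_\lambda$. It is finitely generated, because $i_b^*M$ is compact \cite[Theorem~V.4.1]{FS26}. Choose an irreducible quotient $\pi$. This is an admissible $\Fl$-representation \cite[II.2.8]{Vig96}. For $A=Ri_{b*}\pi[-d_b]$, adjunction gives
\[
H_c^{d_b-j}(\cU,g^*A)\ne0,\qquad d_b-j<d_\lambda.
\]

On the other hand, $\DD A=i_{b!}\pi'[-d_b]$ for a twist $\pi'$ of the contragredient of $\pi$, and both $A$ and $\DD A$ are ULA over $\Fl$ \cite[\S\S V.6--V.7]{FS26}. The dual of $A|_{\cY}[d_\lambda]$ is thus supported over $b$, in degree $d_b-d_\lambda$. By Lemma~\ref{lem:dimension}, Proposition~\ref{prop:criterion} applies to $A|_{\cY}[d_\lambda]$. It gives $R\Gamma_c(\cU,g^*A)\in D^{\ge d_\lambda}$, a contradiction.
\end{proof}

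\subsection{The lower bound for shtuka spaces}
Let $\Sht_{b,V}$ parametrize points $x$ of the support of $\cS_V$ together with an isomorphism $\beta(x)\simeq\mathcal E_b$. For minuscule $V$, this is an infinite-level local Shimura variety and $\cS_V=\Lambda[d]$.

\begin{proposition}\label{prop:lower}
For all $b$ and $V$, and every torsion ring of coefficients, $R\Gamma_c(\Sht_{b,V},\cS_V)\in D^{\ge0}$.
\end{proposition}

\begin{proof}
By d\'evissage we may take the coefficients to be $\Fl$. Choose a closed embedding $r:G\to\mathrm{SL}_m$, so that $G$ is closed in the space of matrices. A point of $\Sht_{b,V}$ is an isomorphism $\mathcal E_1\to\mathcal E_b$ away from $\infty$ with bounded poles. For large $k$ it defines a section of
\[
\mathcal F=\mathcal Hom(r_*\mathcal E_1,r_*\mathcal E_b)(k\infty),
\]
and $\mathcal F$ has positive slopes.

A section of $\mathcal F$ comes from an isomorphism of $G$-torsors away from $\infty$ precisely when the equations of $G$ vanish on it. These equations take values in spaces of sections of vector bundles, which are separated, so the condition is closed. Lying over the support of $\cS_V$ is a further closed condition. Hence $\Sht_{b,V}$ is a closed subdiamond of $\BC(\mathcal F)$.

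Let $Y$ be its preimage in the polydisc of Lemma~\ref{lem:BC}. Reversing modifications makes $Y$ a tower over a finite union of Schubert varieties, and $\cS_V$ is the pullback of a Satake sheaf there. That sheaf is ULA, and its dual lies in degrees $\le-d_\nu$ on $\Gr_\nu$. Points of $\Gr_\nu$ have residual dimension at most $d_\nu$, so Proposition~\ref{prop:criterion} applies.
\end{proof}

\section{Whittaker integrals on the affine Grassmannian}\label{sec:cs}

We need a form of the geometric Casselman--Shalika formula. In equal characteristic the formula is due to \cite{FGV01,NP01}, and for the Witt vector Grassmannian to \cite{ILZ24}. We prove what is needed for $\Gr$, using parity in the spirit of \cite{BGMRR19}. In this section sheaves have $\ell$-adically complete $O$-coefficients.

\subsection{The Whittaker kernel}
Put $S_\lambda=LN\cdot t^\lambda$ for any cocharacter $\lambda$. The exact sequence $0\to E\to B_e\oplus B^+\to B\to0$ gives $S_0=N(B_e)/N(E)$ by d\'evissage. The character $\psi$ therefore defines a rank-one local system $\chi$ on $S_0$. Let $\cL$ be its pullback to $LN$.

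Write $\psi=\psi_E\circ y$, where $\psi_E$ is a nontrivial character of $E$ and $y:N\to\mathbf G_a$ is a homomorphism. Then $\cL$ is pulled back through $y$ from the local system on $B$ attached to the $E$-torsor $B_e\oplus B^+\to B$. In particular, $\cL$ is multiplicative. It is trivial on $L^+N$ and on the root groups $U_\alpha(B)$ with $\alpha$ not simple.

For simple $\alpha$, the restriction of this torsor to $U_\alpha(t^{-1}B^+)$ has connected total space $\BC(\cO(1))\times B^+$. Some value of $\psi_E-1$ is a unit of $O$. Thus the tensor product of $\cL$ with a constant sheaf has no nonzero section on $U_\alpha(t^{-1}B^+)$. Consequently:
\begin{equation}\label{eq:irrelevant}
\begin{gathered}
\text{an $(LN,\cL)$-equivariant complex has zero stalk at every point}\\
\text{fixed by $U_\alpha(t^{-1}B^+)$ for some simple root $\alpha$.}
\end{gathered}
\end{equation}

Let $I\subset L^+G$ be the standard Iwahori subgroup. For an $I$-equivariant complex $F$ on $\Gr$ with bounded support, proper-support pushforward defines a complex $K(F)$ on $LG/I$ with stalks
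\[
K_g(F)=R\Gamma_c(S_0,\chi\otimes g_*F).
\]
It is $(LN,\cL)$-equivariant. If $F$ is equivariant under a parahoric $P\supset I$, then $K(F)$ descends to $LG/P$. Define $K^0(F)$ in the same way, with the constant sheaf in place of $\chi$.

\subsection{Bott--Samelson complexes}
For a simple affine reflection $s$, with parahoric $P_s$, let $\operatorname{Av}_sF$ be the pushforward along $P_s\times^I\Gr\to\Gr$ of the complex induced by $F$. A \emph{Bott--Samelson complex} is obtained by applying finitely many such functors to the skyscraper sheaf $O$ at an $I$-fixed point.

Let $\widetilde W$ be the extended affine Weyl group and $W$ the finite Weyl group. Place the vertex $t^\lambda$ at $\lambda$ in the apartment. Then $U_\alpha(t^nB^+)$ fixes the half-space $\{\alpha\le n\}$. The region
\[
\mathcal C=\{\alpha>-1\text{ for every simple }\alpha\}
\]
is a chamber for the action $u\bullet v=u(v+\rho^\vee)-\rho^\vee$ of $W$. This action is through elements of $\widetilde W$, so $u\bullet w$ is defined for $w\in\widetilde W$. Write $w\subset\mathcal C$ if the alcove of $w$ lies in $\mathcal C$. By \eqref{eq:irrelevant}, $K_w(F)=0$ otherwise.

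\begin{lemma}\label{lem:BS}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $F$ is a Bott--Samelson complex, then $K_w(F)$ has finite free cohomology, concentrated in even degrees.
\item Let $F$ be $I$-equivariant with bounded support and perfect stalks. Then $K_w(F)$ and $K^0_w(F)$ are perfect. Their Euler characteristics $m_w(F)$ and $m^0_w(F)$ satisfy
\begin{equation}\label{eq:euler}
m_w(F)=\sum_{u\in W}\sgn(u)\,m^0_{u\bullet w}(F)\qquad(w\subset\mathcal C).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Every $I$-orbit closure has a Bott--Samelson resolution. The complexes in (ii) therefore lie in the triangulated category generated by Bott--Samelson complexes, and it suffices to treat the latter. We argue by induction.

Let $F$ be the skyscraper at the point defined by a length-zero element $\omega$. Both $K_w(F)$ and $K^0_w(F)$ equal $O$ if $w\omega\in W$, and vanish otherwise. Every $w$ with $w\omega\in W$ lies in $\mathcal C$. Only $u=1$ contributes to \eqref{eq:euler}, and the assertions follow.

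For the inductive step, fix $w\subset\mathcal C$. Base change gives
\[
K_w(\operatorname{Av}_sF)=R\Gamma(wP_s/I,K(F)).
\]
Let $\{\alpha=n\}$, with $\alpha>0$, be the wall between $w$ and $ws$. The group $U_\alpha(t^nB^+)$ has two orbits on the projective line $wP_s/I$: an affine line and a point. Each contains one of $w,ws$.

Suppose that $\alpha$ is not simple or that $n\ge0$. Then $ws\subset\mathcal C$, and $\cL$ is trivial on $U_\alpha(t^nB^+)$. Hence $K(F)$ is constant on the affine line, since the stabilizer is pro-unipotent \cite[Proposition~VI.4.1]{FS26}. We obtain a triangle
\[
K_{w'}(F)[-2]\to K_w(\operatorname{Av}_sF)\to K_{w''}(F),\qquad\{w',w''\}=\{w,ws\}.
\]
The same triangle exists for $K^0$, for every $w$. Both assertions therefore pass from $F$ to $\operatorname{Av}_sF$.

In the remaining case, $\alpha$ is simple and $n=-1$. Then $K_w(\operatorname{Av}_sF)=0$ by \eqref{eq:irrelevant} on $LG/P_s$. Moreover $ws=s_\alpha\bullet w$, so the right side of \eqref{eq:euler} for $\operatorname{Av}_sF$ is
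\[
\sum_u\sgn(u)\bigl(m^0_{u\bullet w}(F)+m^0_{us_\alpha\bullet w}(F)\bigr)=0.\qedhere
\]
\end{proof}

The same induction on stalks shows that a Bott--Samelson complex has free stalks in even degrees. It is also self-dual up to an even shift.

\begin{lemma}\label{lem:minuscule}
A direct summand of a tensor product of minuscule representations is even.
\end{lemma}

\begin{proof}
The Satake sheaf of such a tensor product is the direct image of the shifted constant sheaf on an iterated bundle of flag varieties. Concatenating Bott--Samelson resolutions of the factors gives a birational map onto this bundle. The trace map splits off the constant sheaf. Thus the Satake sheaf is a summand of a Bott--Samelson complex, shifted by the dimension of the bundle.
\end{proof}

\subsection{Satake sheaves}
Let $F_V$ be the pullback of $\cS_V$ under inversion on $L^+G\backslash LG/L^+G$, and put $K_\lambda(V)=K_{t^\lambda}(F_V)$.

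\begin{proposition}\label{prop:CS}
The perfect complex $K_\lambda(V)$ is zero unless $\lambda$ is dominant. For dominant $\lambda$, its cohomology outside degree $-d_\lambda$ is torsion. If $V$ is even, it is a finite free $O$-module placed in degree $-d_\lambda$.
\end{proposition}

\begin{proof}
The first assertion is \eqref{eq:irrelevant}. For the others, we may assume that $F_V$ is supported on one component of $\Gr$.

Let $\Bbbk$ be $\Fl$ or $O[1/\ell]$, and suppose that $F_V\otimes\Bbbk$ is a parity complex. The $I$-orbits have the cohomology of a point, so the argument of \cite[Corollary~2.9 and Theorem~2.12]{JMW14} applies. Namely, on an orbit open in its support, $F_V\otimes\Bbbk$ agrees with a sum of shifted Bott--Samelson complexes. Parity extends this isomorphism and its inverse to $\Gr$. Fitting's lemma then splits off a common summand whose complement has smaller support. By induction, $F_V\otimes\Bbbk$ is a summand of a sum of Bott--Samelson complexes, with shifts all of one parity. By Lemma~\ref{lem:BS}(i), $K_\lambda(V)\otimes^{\mathbf L}\Bbbk$ lies in degrees of one parity.

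For $\Bbbk=O[1/\ell]$, the parity hypothesis always holds. Indeed, it holds on the Witt vector Grassmannian \cite[proof of Lemma~2.1]{Zhu17}, and the comparison of \cite[Corollary~VI.6.7]{FS26} preserves stalks.

To prove the second assertion, we may take $V[1/\ell]$ irreducible of highest weight $\mu$. By geometric Satake, $K^0_{t^\nu}(F_V)=R\Gamma_c(S_{-\nu},F_V)$ lies in one degree, congruent to $d_\mu$ modulo $2$. Its rank is that of the weight space $V(\nu)$. For dominant $\lambda$, \eqref{eq:euler} and Weyl's character formula give
\[
m_{t^\lambda}(F_V)=\pm\sum_u\sgn(u)\operatorname{rk}V(u\bullet\lambda)=\pm\delta_{\lambda\mu}.
\]
By parity, $K_\lambda(V)[1/\ell]=0$ for $\lambda\ne\mu$. For $\lambda=\mu$, the orbit $S_{-\mu}$ meets the support of $F_V$ only in $t^{-\mu}$, where the stalk is $O[d_\mu]$. This proves the second assertion.

If $V$ is even, then $K_\lambda(V)\otimes^{\mathbf L}\Fl$ lies in degrees of one parity. Hence $K_\lambda(V)$ has free cohomology, and the last assertion follows from the second.
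\end{proof}

\section{Exactness and the middle degree}\label{sec:proofs}

\subsection{Unfolding the Whittaker coefficient}
We normalize the Hecke operators so that
\begin{equation}\label{eq:hecke}
i_1^*T_VA=R\Gamma_c(\Gr,\cS_V\otimes\beta^*A).
\end{equation}
Other conventions change $\cS_V$ by inversion, which preserves evenness.

\begin{lemma}\label{lem:unfold}
Let $A\in D(\Bun_G,O/\ell^n)$. The complex $\Phi_V(A)$ has a finite filtration indexed by dominant cocharacters $\lambda$ with $S_\lambda$ meeting the support of $\cS_V$. The graded piece indexed by $\lambda$ is the complex of coinvariants for a smooth action of $N(E)$ on
\[
K_\lambda(V)\otimes_O^{\mathbf L}R\Gamma_c(\Sigma_\lambda,\beta^*A).
\]
\end{lemma}

\begin{proof}
The $S_\lambda$ stratify the support of $\cS_V$ and are stable under $N(E)$ \cite[\S VI.3]{FS26}. By \eqref{eq:hecke}, we obtain a finite filtration with graded pieces $R\Gamma_c(S_\lambda,\cS_V\otimes\beta^*A)_{N,\psi}$.

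Suppose that $\lambda$ is dominant. There is an $LN$-equivariant projection $S_\lambda\to S_0=N(B_e)/N(E)$ with fibre $\Sigma_\lambda$. Hence
\[
N(B_e)\times\Sigma_\lambda\longrightarrow S_\lambda,\qquad(g,\sigma)\longmapsto g^{-1}\sigma,
\]
is a torsor for the diagonal left action of $N(E)$. The original action of $N(E)$ on $S_\lambda$ lifts to right translation on $g$. Moreover $\beta(g^{-1}\sigma)\simeq\beta(\sigma)$.

Pull back to this torsor and take the two sets of coinvariants in the opposite order. The twisted coinvariants for right translation replace $N(B_e)$ by $S_0$ with its local system $\chi$. Integrating over $S_0$ then gives $K(F_V)$. The graded piece is therefore
\[
R\Gamma_c\bigl(\Sigma_\lambda,K(F_V)\otimes\beta^*A\bigr)_{N(E)}.
\]
The complex $K(F_V)$ is $L^+N$-equivariant. By \cite[Proposition~VI.4.1]{FS26}, it is constant on $\Sigma_\lambda$, with value $K_\lambda(V)$.

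If $\lambda$ is not dominant, choose $\lambda'$ such that $\lambda'$ and $\lambda'-\lambda$ are dominant. The $LN$-equivariant map $S_{\lambda'}\to S_\lambda$ is an iterated fibration in affine lines. Pullback along it changes compactly supported cohomology only by a shift. Repeat the calculation on $S_{\lambda'}$. All stalks of the inner integral are now $K_\lambda(V)=0$, so the graded piece vanishes.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Restricting scalars, we may assume that $\Lambda=O/\ell^n$.

Let $A\in\pD^{\ge0}$. By Proposition~\ref{prop:CS}, $K_\lambda(V)$ is the sum of a free module in degree $-d_\lambda$ and a perfect torsion complex. The latter is zero if $V$ is even. By Theorem~\ref{thm:cell}, the free summand contributes only to nonnegative degrees in Lemma~\ref{lem:unfold}, since $N(E)$-coinvariants are exact. Thus $H^i\Phi_V(A)$, for $i<0$, is killed by a power of $\ell$ independent of $A$ and $n$. It vanishes if $V$ is even.

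Now let $A\in\pD^{\le0}$. Since $\Lambda$ is self-injective, $\DD A\in\pD^{\ge0}$. Define $V'$ by $\cS_{V'}=\DD\cS_V$; it is even if $V$ is. Put $\pi=H^i(i_1^*T_VA)$ with $i>0$. Compatibility of Hecke operators with duality \cite[Theorem~IX.2.2]{FS26} identifies its smooth dual as
\[
\pi^\vee=H^{-i}(i_1^*T_{V'}\DD A).
\]
Apply the first part to $V'$ and $\psi^{-1}$. It shows that $(\pi^\vee)_{N,\psi^{-1}}$ is killed by a fixed power of $\ell$, and is zero if $V$ is even. By Proposition~\ref{prop:rodier}(iii), the same holds for $\pi_{N,\psi}$.

Finally, Proposition~\ref{prop:rodier}(ii)--(iii) gives the assertions for $R\Hom(i_{1!}W_\psi,T_VA)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shimura}]
Let $s:\Spa C\to\Bun_G$ classify $\mathcal E_b$. The description of $\operatorname{Aut}(\mathcal E_b)$ in \cite[Proposition~III.5.1]{FS26} shows that $s_!\Lambda$ is supported on the stratum $b$, where it lies in degree $2d_b$. Hence $s_!\Lambda\in\pD^{\le d_b}$. Base change and \eqref{eq:hecke} give
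\[
R\Gamma_c(\Sht_{b,V},\cS_V)=i_1^*T_V(s_!\Lambda).
\]
For even $V$, Theorem~\ref{thm:exact} and Proposition~\ref{prop:lower} show that the Whittaker coinvariants of this complex lie in degrees $[0,d_b]$. Take $V$ minuscule and use Lemma~\ref{lem:minuscule}. The last assertion of the theorem follows because twisted coinvariants are exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Let $i>0$ or $i<0$, according to the hypothesis, and let $e_m$ be the idempotents of Proposition~\ref{prop:rodier}. Hecke operators preserve ULA objects, so $P=e_m\,i_1^*T_VA$ is a perfect complex over $\cO_L$ \cite[Proposition~VII.7.9 and Theorem~IX.2.2]{FS26}.

Each $A/\ell^n$ is an iterated extension of $A\otimes^{\mathbf L}\Fl$. By Theorem~\ref{thm:exact} and Proposition~\ref{prop:rodier}(i), a fixed power of $\ell$ kills $H^i(P/\ell^n)$ for all $n$. This group contains $H^i(P)/\ell^n$, so $H^i(P)$ is torsion. Proposition~\ref{prop:rodier}(ii) now gives
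\[
H^iR\Hom(i_{1!}W_\psi,T_VA[1/\ell])=0\qquad\text{for all }V.
\]

By definition, $c_\psi$ is right adjoint to the spectral action on $i_{1!}W_\psi$. The displayed groups are therefore the groups $H^i(\Par_G,c_\psi(A[1/\ell])\otimes V)$. The stack $\Par_G$ is a disjoint union of quotients of affine schemes by $\widehat G$, which is linearly reductive over $L$. Their vanishing for all $V$ thus implies $\mathcal H^ic_\psi(A[1/\ell])=0$.
\end{proof}

\appendix

\section{Compact approximation of the Whittaker representation}\label{app:rodier}

The method here is Rodier's \cite{Rod75}. We give a proof because we need the result over $O$ and for every $p$.

\begin{proposition}\label{prop:rodier}
There are idempotents $e_m$, $m\gg0$, attached to $O^\times$-valued characters of compact open pro-$p$ subgroups of $G(E)$, with the following properties. Let $\pi$ be a smooth representation of $G(E)$ on an $O$-module.
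\begin{enumerate}[label=\textup{(\roman*)}]
\item The maps $e_{m+1}:e_m\pi\to e_{m+1}\pi$ are split injective, and their colimit is $\pi_{N,\psi}$.
\item The representation $W_\psi$ is projective, and $\Hom(W_\psi,\pi)=\varprojlim_me_m\pi$ with surjective transition maps.
\item A power of $\ell$ kills $\pi_{N,\psi}$ if and only if it kills $\Hom(W_\psi,\pi)$. If $\pi$ is an $O/\ell^n$-module, this holds if and only if it kills $(\pi^\vee)_{N,\psi^{-1}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $\mathfrak g=\operatorname{Lie}G(E)$ as a $\Qp$-vector space. The $E$-rational cocharacter $h=2\rho^\vee$ gives a grading $\mathfrak g=\bigoplus\mathfrak g_j$ by even integers. Put $\mathfrak n=\bigoplus_{j>0}\mathfrak g_j$ and $\mathfrak b^-=\bigoplus_{j\le0}\mathfrak g_j$. Write
\[
\psi(\exp X)=\psi_0(\xi(X)),
\]
where $\psi_0$ is a character of $\Qp$ with kernel $\Zp$ and $\xi$ is a linear form supported on $\mathfrak g_2$. Under an invariant form, $\xi$ corresponds to a regular nilpotent element of $\mathfrak g_{-2}$. By $\mathfrak{sl}_2$-theory, the pairing $\xi([X,Z])$ on $\mathfrak n\times\mathfrak b^-$ has no kernel in $\mathfrak n$.

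Choose a graded lattice $\fL^-\subset\mathfrak b^-$, and put
\[
\fL^+=\{X\in\mathfrak n:\xi([X,\fL^-])\subset\Zp\},\qquad\fL=\fL^+\oplus\fL^-.
\]
Below, $c$ denotes a constant independent of $m$. For large $m$, the set $\exp(p^m\fL)$ is a group. It is the product, in either order, of its subgroups $\exp(p^m\fL^\pm)$. Define
\[
\theta_m(\exp X\exp Z)=\psi_0(p^{-2m}\xi(X)),\qquad X\in p^m\fL^+,\quad Z\in p^m\fL^-.
\]
Moving $\exp Z$ past $\exp X$ changes $X$ by the $\mathfrak n$-component of $[Z,X]$, modulo $p^{3m-c}\fL$. Since $\xi([Z,X])\in p^{2m}\Zp$, the function $\theta_m$ is a character for large $m$.

Conjugate by $h(p)^{-m}$. The two subgroups become groups $N_m$, increasing to $N(E)$, and groups $B_m$, decreasing to $1$. The character becomes $\psi$ on $N_m$ and is trivial on $B_m$. Let $e_m$ be its idempotent. It is the product, in either order, of the idempotents of $(N_m,\psi)$ and $(B_m,1)$. Consequently
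\[
e_me_{m+1}e_m=[N_{m+1}:N_m]^{-1}\sum_{n\in N_{m+1}/N_m}\psi(n)^{-1}e_mne_m.
\]

Before conjugation by $h(p)^{-m}$, an element $n\in N_{m+1}$ has the form $\exp X$ with $X\in p^{m-c}\fL^+$. For large $m$, it normalizes $\exp(p^m\fL)$, and
\[
\theta_m(\exp X\exp Z\exp(-X))=\psi_0(p^{-2m}\xi([X,Z]))\qquad(Z\in p^m\fL^-).
\]
By the definition of $\fL^+$, it fixes $\theta_m$ only if $X\in p^m\fL^+$. Thus $e_mne_m=0$ unless $n\in N_m$, and
\begin{equation}\label{eq:rodier}
e_me_{m+1}e_m=[N_{m+1}:N_m]^{-1}e_m.
\end{equation}

The scalar is a power of $p$, so the maps in (i) are split injective. They are given by $\psi$-averaging over $N_{m+1}$. Every vector is fixed by some $B_m$, and a vector dies in $\pi_{N,\psi}$ exactly when one of its $\psi$-averages vanishes. This identifies the colimit and proves (i).

Let $\mathcal H$ be the Hecke algebra. Applying (i) to the regular representation gives $W_\psi=\varinjlim\mathcal He_m$. The terms are projective, and the transition maps are split injective by \eqref{eq:rodier}. This proves (ii).

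By (i) and (ii), a power of $\ell$ kills either of the first two modules in (iii) exactly when it kills every $e_m\pi$. The construction for $\psi^{-1}$ uses the same groups with inverse characters. For the resulting idempotents $e'_m$, we have $e'_m\pi^\vee=\Hom(e_m\pi,O/\ell^n)$. Since $O/\ell^n$ is an injective cogenerator over itself, (iii) follows.
\end{proof}

\end{document}
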